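\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,enumerate}

\def\ML{\operatorname{ML}}
\def\MCG{\operatorname{MCG}}
\def\Thu{\operatorname{Thu}}
\def\dist{\operatorname{dist}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\tr{\operatorname{tr}}
\def\R{\mathbb{R}}
\def\K{\mathbb{K}}
\def\CC{\mathcal{C}}
\def\GG{\mathcal{G}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{Counting curves for arbitrary length functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of simple curves of a given type and of length at most $L$ on a surface $\Sigma$ is asymptotic to $cL^{6g-6+2r}$ for every left-invariant metric on $\pi_1(\Sigma)$ quasi-isometric to a word metric. This includes the word length of any finitely generated group in which $\pi_1(\Sigma)$ is undistorted. In this generality the statement fails for some power of each non-simple primitive curve. When $\Sigma$ is closed we obtain the same asymptotics, for curves of every type, for the translation length of any quasi-isometrically embedded linear representation. The counting theorems come from a subadditive ergodic theorem for mapping class group orbits, which does not require the length to extend continuously to geodesic currents.
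\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be the fundamental group of a compact, connected, oriented surface $\Sigma$ whose genus $g$ and number $r$ of boundary components satisfy $3g+r>3$, and put $d=6g-6+2r$. A \emph{length function} on $\Gamma$ is a function $f:\Gamma\to[0,\infty)$ such that
$$f(1)=0,\qquad f(w^{-1})=f(w),\qquad f(uw)\leq f(u)+f(w).$$
It is \emph{undistorted} if, up to additive and multiplicative constants, it is bounded below by the word length of a finite generating set of $\Gamma$. The displacement of a base point under any isometric action of $\Gamma$ is a length function. So is the restriction of the word length of any finitely generated group containing $\Gamma$. We will show that these properties alone imply Mirzakhani's asymptotic formula for the number of simple curves.

Curves will be closed, unoriented, essential and non-peripheral, and are taken up to free homotopy. A curve is \emph{of type} $\gamma_0$ if it lies in the orbit of $\gamma_0$ under the mapping class group $\MCG=\MCG(\Sigma)$. Fix a hyperbolic metric on $\Sigma$ with geodesic boundary. Let $\ell$ denote hyperbolic length, $D$ the diameter of $\Sigma$, and $o$ a base point in the universal cover. For each curve $\gamma$ choose an element $w_\gamma\in\Gamma$ which represents it, with either orientation, and whose axis passes within $D$ of $o$.

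A length function has a \emph{drift} $\chi_f(\lambda)$ along each measured lamination $\lambda$. To compute it, follow a $\lambda$-random leaf for time $t$, close it up by short arcs to a based loop $w_t$, and multiply the limit of the mean of $f(w_t)/t$ by $\ell(\lambda)$. The first result says that the drift along typical laminations governs the length of typical simple curves. We write $\CC(\Sigma)$ for the space of currents, $\mu_{\Thu}$ for the Thurston measure on the space $\ML\subset\CC(\Sigma)$ of measured laminations, and $C_{\gamma_0}>0$ for the constant in Mirzakhani's theorem (see Theorem \ref{es}).

\begin{thm}\label{kingman}
Let $f$ be any length function on $\Gamma$ and let $\gamma_0$ be a simple curve or a power of one. Then, in the weak-$*$ topology for measures on $\CC(\Sigma)\times\R$,
$$\lim_{L\to\infty}\frac1{L^d}\sum_{\gamma\in\MCG\cdot\gamma_0}\delta_{\frac1L(\gamma,\,f(w_\gamma))}=C_{\gamma_0}\cdot(\mathrm{id},\chi_f)_*\mu_{\Thu}.$$
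\end{thm}

For linear representations we can treat all curves and all eigenvalues. Let $\K$ be $\R$, $\mathbb C$ or a non-archimedean local field. For $A\in\GL_n(\K)$ let $\Lambda(A)\in\R^n$ list the logarithms of the absolute values of its eigenvalues, in decreasing order. For a representation $\rho:\Gamma\to\GL_n(\K)$ let $\Lambda_\rho(\lambda)$ be $\ell(\lambda)$ times the vector of Lyapunov exponents of $\rho$ along the leaves of $\lambda$.

\begin{thm}\label{oseledets}
Suppose that $\Sigma$ is closed. For every representation $\rho:\Gamma\to\GL_n(\K)$ and every curve $\gamma_0$ we have, on $\CC(\Sigma)\times\R^n$,
$$\lim_{L\to\infty}\frac1{L^d}\sum_{\gamma\in\MCG\cdot\gamma_0}\delta_{\frac1L(\gamma,\,\Lambda(\rho(w_\gamma)))}=C_{\gamma_0}\cdot(\mathrm{id},\Lambda_\rho)_*\mu_{\Thu}.$$
\end{thm}

These are versions of the theorems of Kingman and Oseledets for closed curves. The difficulty is that closed curves form a null set in $\ML$ and that the drift need not be continuous. For example, let $a,b$ be standard generators for the one-holed torus, and map them to a translation and a reflection in the infinite dihedral group $D_\infty$. This embeds $\Gamma$ in $\Gamma\times D_\infty$ as a graph. For the product word metric the simple curve $a^nb$ has stable length $n+1$, while $a=\lim\frac1n(a^nb)$ has stable length greater than $1$. Approximation of Lyapunov exponents by \emph{some} periodic orbits is known for hyperbolic systems \cite{Kal}, but here the orbits are prescribed and we need almost all of them. The growth of $\SL_2(\R)$-representations along simple curves on the punctured torus is studied in \cite{GM}.

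\medskip
\noindent\textbf{Counting curves.}
Mirzakhani \cite{Mir1,Mir2} showed that the number of curves of a given type and of hyperbolic length at most $L$ is asymptotic to a multiple of $L^d$. Following a conjecture of Chas \cite{Cha}, Erlandsson \cite{Erl} proved the same for the word length of a simple generating set of $\Gamma$, by writing it as an intersection number and applying \cite{ES1}. Erlandsson, Parlier and Souto \cite{EPS} extended this to all discrete cocompact actions on geodesic spaces, and so to all finite generating sets of $\Gamma$ itself. More generally, one can count with respect to any positive, homogeneous, continuous function on currents \cite{RS,ES2}. Criteria for a length to extend to such a function are given in \cite{MT1,CR}; see also \cite{MT2}. All these counting results rest on continuity. Theorems \ref{kingman} and \ref{oseledets} let us do without it.

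As for word length, set
$$\ell_f(\gamma)=\min\{f(w)\,:\,w\in\Gamma\text{ represents }\gamma\}.$$

\begin{thm}\label{count}
Let $f$ be an undistorted length function on $\Gamma$ and let $\gamma_0$ be a simple curve or a power of one. Then
$$\lim_{L\to\infty}\frac{|\{\gamma\in\MCG\cdot\gamma_0\,:\,\ell_f(\gamma)\leq L\}|}{L^{6g-6+2r}}=C_{\gamma_0}\cdot\mu_{\Thu}(\{\lambda\in\ML\,:\,\chi_f(\lambda)\leq1\}),$$
and this number is positive and finite.
\end{thm}

In particular, let $G$ be any group with a finite generating set $S$, containing $\Gamma$ as an undistorted subgroup. The theorem applies to $f=|\cdot|_S$, in which case we write $\ell_S$ for $\ell_f$. Such subgroups exist in right-angled Artin groups \cite{CW}, in mapping class groups \cite{CLM} and in $\SL_3(\mathbb Z)$ \cite{LRT}. If $G$ has linearly bounded conjugators, then one may also minimize over the conjugacy class in $G$, with the same limit (Remark \ref{ambient}).

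The counting theorems for continuous lengths hold for simple and non-simple curves alike. In the generality of Theorem \ref{count} the two behave differently.

\begin{thm}\label{sharp}
A primitive curve $\gamma_1$ is simple if and only if the limit
$$\lim_{L\to\infty}\frac{|\{\gamma\in\MCG\cdot\gamma_1^k\,:\,\ell_S(\gamma)\leq L\}|}{L^{6g-6+2r}}$$
exists for every $k\geq1$ and every finite generating set $S$ of every group containing $\Gamma$ as an undistorted subgroup.
\end{thm}

For linear groups there is no such obstruction. Let $\ell_\rho(\gamma)$ be the Euclidean norm of $\Lambda(\rho(w_\gamma))$. When $\rho$ takes values in $\SL_n(\K)$ this is, up to scale, the translation length on the associated symmetric space or building.

\begin{thm}\label{countlinear}
Suppose that $\Sigma$ is closed and that $\rho:\Gamma\to\SL_n(\K)$ is a quasi-isometric embedding, that is, $\log\|\rho(w)\|$ grows linearly in the word length of $w$. Then for every curve $\gamma_0$,
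$$\lim_{L\to\infty}\frac{|\{\gamma\in\MCG\cdot\gamma_0\,:\,\ell_\rho(\gamma)\leq L\}|}{L^{6g-6}}=C_{\gamma_0}\cdot\mu_{\Thu}(\{\lambda\in\ML\,:\,\|\Lambda_\rho(\lambda)\|\leq1\}),$$
and this number is positive and finite.
\end{thm}

Through the adjoint representation this covers all undistorted closed surface subgroups of semisimple Lie groups. The result was known for Borel Anosov representations, whose eigenvalue lengths extend continuously to currents (see \cite{BCLS,MZ}). There are, however, quasi-isometric embeddings of surface groups which are not even limits of Anosov representations \cite{Tso}.

The idea of the proofs is to show that each segment, of length a small multiple of $L$, of a typical curve of length $L$ is followed closely by a set of laminations of definite Thurston measure, and that these sets have bounded overlap. If many curves had a segment on which $f$ behaves badly, then so would a set of laminations of positive measure, contrary to Kingman's theorem. As in \cite{Erl}, we estimate distances by counting crossings with a filling curve. The method gives no error terms.

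Section \ref{background} collects what we need about currents. Theorems \ref{kingman} and \ref{oseledets} are proved in Section \ref{sectionproof}, Theorems \ref{count} and \ref{countlinear} in Section \ref{counting}, and Theorem \ref{sharp} in Section \ref{nonsimple}.

\section{Background}\label{background}

General references for this section are \cite{Bon,ES2}. The letters $C$ and $c$ stand for positive constants which may change from line to line. They never depend on the scale $L$, or on the curve or mapping class being counted.

We view the universal cover $\tilde\Sigma$ as a convex subset of $\mathbb H^2$ and write $|w|=\dist(o,wo)$ for $w\in\Gamma$. This is comparable to word length. Let $\GG$ be the space of complete unoriented geodesics in $\tilde\Sigma$, and $\Omega\subset T^1\Sigma$ the compact set of vectors tangent to their projections. A \emph{current} is a $\Gamma$-invariant Radon measure $\mu$ on $\GG$. Its product with arc length gives a measure $\hat\mu$ on $\Omega$, invariant under the geodesic flow and the flip $v\mapsto-v$, of total mass $\ell(\mu)$. A primitive curve is identified with the counting measure on its lifts, and its $k$-th power with $k$ times this measure.

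The sets $\{\ell\leq R\}\subset\CC(\Sigma)$ are compact. The intersection form $\iota$ is continuous, bilinear and $\MCG$-invariant. A lift of $\phi\in\MCG$ acts on $\GG$ by a homeomorphism, again denoted $\phi$, which normalizes $\Gamma$ and preserves the cyclic order of endpoints. The Thurston measure is $\MCG$-invariant, positive on non-empty open subsets of $\ML$, and homogeneous of degree $d$. We use Mirzakhani's theorem in the following form.

\begin{thm}[Erlandsson--Souto, {\cite[Theorem 8.1]{ES2}}]\label{es}
For every curve $\gamma_0$ there is $C_{\gamma_0}>0$ such that the measures $L^{-d}\sum_{\gamma\in\MCG\cdot\gamma_0}\delta_{\gamma/L}$ on $\CC(\Sigma)$ converge to $C_{\gamma_0}\mu_{\Thu}$ in the weak-$*$ topology as $L\to\infty$.
\end{thm}

Almost every $\lambda\in\ML$ is minimal, filling and uniquely ergodic \cite{Mas}. For such $\lambda$, the measure $\hat\lambda$ is the average of an ergodic measure and its image under the flip. If $\Sigma$ is closed, then for almost every $\lambda$ the complementary regions are ideal triangles and $\hat\lambda$ is itself ergodic. Indeed, the flow on oriented leaves corresponds to the vertical flow on the connected orientation double cover of a quadratic differential with simple zeros. This flow is uniquely ergodic for almost every rotation of the differential \cite{KMS}, and the Masur--Veech measure is rotation invariant and projects to the class of $\mu_{\Thu}$. We call laminations with the properties in this paragraph \emph{generic}.

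Fix a primitive filling curve $\sigma$. Its stabilizer in $\MCG$ is finite, and a geodesic segment of length $t$ meets at most $C(1+t)$ of its lifts. For each curve $\gamma_0$ we have
\begin{equation}\label{compare}
c\,\ell(\mu)\leq\iota(\sigma,\mu)\leq C\,\ell(\mu)\qquad\text{for all }\mu\in\ML\,\cup\,\MCG\cdot\gamma_0.
\end{equation}
This follows by compactness, since the orbit accumulates projectively only on measured laminations.

The next lemma allows us to count mapping classes instead of curves, even when $\gamma_0$ has infinite stabilizer.

\begin{lemma}\label{short}
For every curve $\gamma_0$ there is $C$ such that each curve $\gamma$ of type $\gamma_0$ can be written as $\phi\gamma_0$ with $\ell(\phi^{-1}\sigma)\leq C\ell(\gamma)$.
\end{lemma}

\begin{proof}
We may assume that $\gamma_0$ is primitive. Fix a graph $H_0\supset\partial\Sigma$ with geodesic edges which cuts $\Sigma$ into discs, and realize $\gamma$ as a geodesic. Let $H$ be minimal among the subgraphs of $\gamma\cup H_0$ which contain $\gamma\cup\partial\Sigma$ and cut $\Sigma$ into discs. Its length is at most $C\ell(\gamma)$.

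By minimality, $H$ has no vertex of valence one, and each edge outside $\gamma\cup\partial\Sigma$ has the same face on both sides. So $H$ has no more faces than $\Sigma\setminus\gamma$ has components, a number bounded in terms of $\gamma_0$. By Euler's formula, $H$ has boundedly many edges once vertices of valence two are suppressed. As $\gamma$ traverses each edge at most once, the pairs $(H,\gamma)$ fall into finitely many classes under orientation preserving homeomorphisms of $\Sigma$.

In each class fix a model $(H_i,\psi_i\gamma_0)$ with $\psi_i\in\MCG$, and homotope $\psi_i\sigma$ to an edge loop in $H_i$. If $\psi$ carries the model to $(H,\gamma)$, then $\phi=\psi\psi_i$ satisfies $\phi\gamma_0=\gamma$, and $\phi\sigma$ is a loop of boundedly many edges of $H$. Hence $\ell(\phi\sigma)\leq C\ell(\gamma)$. Since $\iota(\sigma,\phi^{-1}\sigma)=\iota(\phi\sigma,\sigma)$, the claim follows from \eqref{compare} for the orbit of $\sigma$.
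\end{proof}

\section{Proof of Theorems \ref{kingman} and \ref{oseledets}}\label{sectionproof}

\subsection{The defect of a segment}

Call $f:\Gamma\to\R$ \emph{admissible} if $f(uw)\leq f(u)+f(w)$ for all $u,w$ and, in case $\Sigma$ has boundary, also $f(w^{-1})=f(w)$. Subadditivity gives $|f(w)|\leq C(1+|w|)$ and $|f(uwu')-f(w)|\leq C(1+|u|+|u'|)$.

Choose a compactly supported Lipschitz function $\omega\geq0$ on $\tilde\Sigma$ whose translates sum to $1$, and put
$$f(x,y)=\sum_{u,w\in\Gamma}\omega(u^{-1}x)\,\omega(w^{-1}y)\,f(u^{-1}w)\qquad(x,y\in\tilde\Sigma).$$
This function is $\Gamma$-invariant and locally Lipschitz, and $f(x,z)\leq f(x,y)+f(y,z)$. Moreover
\begin{equation}\label{coarse}
|f(x,y)-f(u^{-1}w)|\leq C\big(1+\dist(x,uo)+\dist(y,wo)\big).
\end{equation}
In particular, moving $x$ and $y$ by at most $t$ changes $f(x,y)$ by at most $C(1+t)$.

A \emph{segment} is an oriented compact subarc $I=[x,y]$ of a geodesic in $\GG$. We write $|I|$ for its length and $f(I)=f(x,y)$. For $v\in\Omega$ let $v[a,b]$ be a lift of the geodesic of $v$, run from time $a$ to time $b$. For $T\geq1$ define
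$$h_T(v)=\frac{f(v[0,T])+f(v[0,-T])}{2T},\qquad F_T(\mu)=\int h_T\,d\hat\mu=\frac1T\int f(v[0,T])\,d\hat\mu(v).$$
The function $h_T$ is Lipschitz and flip invariant, and $|h_T|\leq C_f$ for a constant $C_f$ independent of $T$. The function $F_T$ is continuous and homogeneous on $\CC(\Sigma)$. By subadditivity the drift
$$\chi_f(\mu)=\lim_{T\to\infty}F_T(\mu)$$
exists. It is measurable and homogeneous, and $|\chi_f|\leq C_f\ell$.

Let $h_T(I)$ be the integral of $h_T$ along $I$. The \emph{defect} of $I$ is
$$\Delta_T(I)=\min_{|z|\leq C_f}\ \max_{J\subset I}\ \max\Big\{\big|f(J)-z|J|\big|,\ \big|h_T(J)-z|J|\big|\Big\},$$
where $J$ runs over the subsegments of $I$, with both orientations. Thus the defect is small when $f$ and $h_T$ grow along $I$ at a common constant rate. It can only decrease on passing to a subsegment.

If the endpoints of $I'$ are within $2$ of those of $I$, then
\begin{equation}\label{stable}
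|\Delta_T(I)-\Delta_T(I')|\leq C_T
\end{equation}
with $C_T$ independent of the segments. Indeed, by convexity each subsegment $J$ of one has its endpoints within $2$ of those of a subsegment $J'$ of the other. Their lengths and their values of $f$ differ by a bounded amount. So do $h_T(J)$ and $h_T(J')$, because $J$ and $J'$ are exponentially close away from their ends and $h_T$ is Lipschitz.

\subsection{The proof}

Given $\eps,\delta,T,L$, call a curve \emph{regular} if every segment $I$ on its lifts with $|I|\leq\delta L$ satisfies $\Delta_T(I)\leq\eps L$, and \emph{irregular} otherwise. A segment may cover several periods of the curve. Both theorems follow from the fact that few curves are irregular.

\begin{prop}\label{regular}
Let $\gamma_0$ be a curve and $R,\eta>0$. Consider the statement that for every admissible $f$ and every $\eps>0$,
$$\limsup_{T\to\infty}\,\limsup_{L\to\infty}\frac{|\{\gamma\in\MCG\cdot\gamma_0\,:\,\ell(\gamma)\leq RL,\ \gamma\text{ irregular}\}|}{L^d}\leq\eta.$$
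\begin{enumerate}[(i)]
\item If $\gamma_0$ is a simple curve or a power of one, this holds for every $\delta>0$.
\item If $\Sigma$ is closed, this holds for some $\delta=\delta(\gamma_0,R,\eta)>0$.
\end{enumerate}
\end{prop}

We postpone the proof to Section \ref{following} and first deduce the theorems. Let $P:\MCG\cdot\gamma_0\to\R^n$ be a function, and let $G_T:\CC(\Sigma)\to\R^n$ be continuous homogeneous functions converging pointwise to $\chi$. We say that $G_T$ \emph{approximates} $P$ if for all $R,\eps>0$,
$$\lim_{T\to\infty}\,\limsup_{L\to\infty}\frac{|\{\gamma\in\MCG\cdot\gamma_0\,:\,\ell(\gamma)\leq RL,\ \|P(\gamma)-G_T(\gamma)\|>\eps L\}|}{L^d}=0.$$

\begin{lemma}\label{approx}
If $G_T$ approximates $P$, then the measures $L^{-d}\sum_\gamma\delta_{\frac1L(\gamma,P(\gamma))}$ converge to $C_{\gamma_0}(\mathrm{id},\chi)_*\mu_{\Thu}$.
\end{lemma}

\begin{proof}
Let $\Psi$ be continuous and compactly supported on $\CC(\Sigma)\times\R^n$. By Theorem \ref{es}, the sums $L^{-d}\sum_\gamma\Psi(\gamma/L,G_T(\gamma)/L)$ tend to $C_{\gamma_0}\int\Psi(\lambda,G_T(\lambda))\,d\mu_{\Thu}$. As $T\to\infty$ this tends to $C_{\gamma_0}\int\Psi(\lambda,\chi(\lambda))\,d\mu_{\Thu}$ by dominated convergence. Only $O(L^d)$ curves contribute to the sums, and $\Psi$ is bounded and uniformly continuous. So the error made by replacing $G_T$ with $P$ tends to $0$ when first $L$ and then $T$ tends to infinity.
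\end{proof}

\begin{proof}[Proof of Theorem \ref{kingman}]
Fix $R>0$ and an integer $k\geq1$, and take $\delta=kR$. Let $\gamma$ be regular with $\ell(\gamma)\leq RL$, and let $x$ be a point on the axis of $w_\gamma$ within $D$ of $o$. The segment $I=[x,w_\gamma^kx]$ has length at most $\delta L$, and $h_T(I)=kF_T(\gamma)$. By regularity and \eqref{coarse},
\begin{equation}\label{powers}
|f(w_\gamma^k)-kF_T(\gamma)|\leq2\eps L+C.
\end{equation}
Take $k=1$. As $\eps$ and $\eta$ are arbitrary in Proposition \ref{regular}(i), the functions $F_T$ approximate $\gamma\mapsto f(w_\gamma)$. Now apply Lemma \ref{approx}.
\end{proof}

For a non-simple curve we only control segments shorter than a period. We assemble them with a crude form of the avalanche principle of Goldstein and Schlag \cite{GS}. Give $\K^n$ and its exterior powers the Euclidean, Hermitian or supremum norm, according to the field. By the Cartan decomposition, a matrix $A$ has singular values $s_1(A)\geq\dots\geq s_n(A)$ with $\|\wedge^kA\|=s_1\cdots s_k$. The ratio of the two largest singular values of $\wedge^kA$ is $s_k/s_{k+1}$.

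\begin{lemma}\label{avalanche}
Let $B_i\in\GL_q(\K)$, $i\in\mathbb Z/N\mathbb Z$, satisfy $s_2(B_i)\leq\kappa\, s_1(B_i)$ and $\|B_iB_{i+1}\|\geq\theta\|B_i\|\|B_{i+1}\|$, where $0<\theta\leq1$ and $2qN\kappa\leq(\theta/2)^N$. Then $B_1\cdots B_N$ has spectral radius at least $\frac1{2q}(\theta/2)^N\prod\|B_i\|$.
\end{lemma}

\begin{proof}
There are rank one matrices $E_i$ with $\|E_i\|=\|B_i\|$ and $\|B_i-E_i\|\leq\kappa\|B_i\|$. Since $\kappa\leq\theta/4$, we have $\|E_iE_{i+1}\|\geq\frac\theta2\|B_i\|\|B_{i+1}\|$. Writing each $E_i$ as a column times a row shows that
$$|\tr(E_1\cdots E_N)|=\frac{\prod\|E_iE_{i+1}\|}{\prod\|E_i\|}\geq(\theta/2)^N\prod\|B_i\|.$$
Replacing the $E_i$ by the $B_i$ changes the trace by at most $qN\kappa\prod\|B_i\|$. Finally, the spectral radius is at least $1/q$ times the absolute value of the trace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oseledets}]
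The functions $f_k(w)=\log\|\wedge^k\rho(w)\|$, $0\leq k\leq n$, are admissible, and $f_0=0$. Let $h_{k,T}$ and $F_{k,T}$ be the associated functions. The coordinates of $\Lambda_\rho$ are $\chi_{f_k}-\chi_{f_{k-1}}$. Let $b_k(\gamma)$ be the logarithm of the spectral radius of $\wedge^k\rho(w_\gamma)$, so that the coordinates of $\Lambda(\rho(w_\gamma))$ are $b_k-b_{k-1}$. By Lemma \ref{approx} it is enough to show that $F_{k,T}$ approximates $b_k$.

Fix $R,\eta,\beta>0$. Take $\delta$ from Proposition \ref{regular}(ii), an integer $N\geq\max\{2,2R/\delta\}$, and $\eps=\beta/(32N^2)$. Let $\gamma$ have length at most $RL$ and be regular for $f_1,\dots,f_n$, and put $a_k=F_{k,T}(\gamma)$. We claim that if $L$ is large, then
\begin{equation}\label{claim}
|b_k-a_k|\leq(n^2+1)\beta L\qquad\text{for all }k.
\end{equation}
This suffices, since the excluded curves contribute at most $n\eta$ to the double limit, and $\eta$ and $\beta$ are arbitrary.

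Divide the axis of $w_\gamma$ into consecutive segments $I_i=[x_i,x_{i+1}]$ of equal length, with $x_{i+N}=w_\gamma x_i$. Choose $u_i\in\Gamma$ with $\dist(u_io,x_i)\leq D$ and $u_{i+N}=w_\gamma u_i$. The elements $w_i=u_i^{-1}u_{i+1}$ are $N$-periodic in $i$, and $w_1\cdots w_N$ is conjugate to $w_\gamma$. Apply regularity to $I_i\cup I_{i+1}$ and use \eqref{coarse}. For large $L$, the five numbers
$$f_k(w_i),\quad f_k(w_{i+1}),\quad\tfrac12f_k(w_iw_{i+1}),\quad h_{k,T}(I_i),\quad h_{k,T}(I_{i+1})$$
lie within $2\eps L$ of a common value. As $\sum_{i=1}^Nh_{k,T}(I_i)=a_k$, we obtain
\begin{equation}\label{pieces}
|f_k(w_i)-a_k/N|\leq4N\eps L,\qquad f_k(w_iw_{i+1})\geq f_k(w_i)+f_k(w_{i+1})-8\eps L.
\end{equation}
In particular $\sum_{i=1}^Nf_k(w_i)$ is within $\beta L/8$ of $a_k$. This sum bounds $b_k$ from above, which gives one half of \eqref{claim}.

Call $k$ a \emph{corner} if $k\in\{0,n\}$ or if $2a_k-a_{k-1}-a_{k+1}\geq\beta L$. We show that $b_k\geq a_k-\beta L$ at every corner. For $k\in\{0,n\}$ this holds because $b_k=\sum_if_k(w_i)$. At any other corner, \eqref{pieces} gives
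$$\log\frac{s_k(\rho(w_i))}{s_{k+1}(\rho(w_i))}=(2f_k-f_{k-1}-f_{k+1})(w_i)\geq\frac{\beta L}N-16N\eps L=\frac{\beta L}{2N}.$$
Put $B_i=\wedge^k\rho(w_i)$, $\kappa=e^{-\beta L/2N}$ and $\theta=e^{-8\eps L}$. Then $\theta^N=\sqrt\kappa$, so Lemma \ref{avalanche} applies for large $L$. It yields $b_k\geq\sum_if_k(w_i)-8N\eps L-C\geq a_k-\beta L$.

Between two consecutive corners, the second differences of $(a_k)$ are at least $-\beta L$. So $a_k$ exceeds the linear interpolation of its values at these corners by at most $n^2\beta L$. The sequence $(b_k)$ is concave and so lies above its own linear interpolation. This proves \eqref{claim}.
\end{proof}

\subsection{Following curves with laminations}\label{following}

We now turn to Proposition \ref{regular}. The first step is the corresponding statement for leaves of typical laminations. For $A,\eps>0$ put
$$\mathcal B_{T,L}=\{v\in\Omega\,:\,\Delta_T(v[-AL,AL])>\eps L/2\}.$$

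\begin{lemma}\label{leaves}
For every admissible $f$ and all $A,\eps,R>0$,
$$\lim_{T\to\infty}\,\limsup_{L\to\infty}\int_{\{\ell\leq R\}}\hat\lambda(\mathcal B_{T,L})\,d\mu_{\Thu}(\lambda)=0.$$
\end{lemma}

\begin{proof}
Let $\lambda$ be generic, and put $z=\chi_f(\lambda)/\ell(\lambda)$ and $z_T=F_T(\lambda)/\ell(\lambda)$. Either $\hat\lambda$ is ergodic, or it has two ergodic components exchanged by the flip. In the second case $\Sigma$ has boundary and $f$ is symmetric, so each of the functions $h_T$ and $v\mapsto f(v[0,t])$ has the same integral over both components. In either case the ergodic theorems of Kingman \cite{Kin} and Birkhoff give
$$f(v[0,t])/t\to z,\qquad h_T(v[0,t])/t\to z_T$$
in $\hat\lambda$-measure. By invariance under the flow and the flip, for fixed $a,b\in[-A,A]$ we have
$$f(v[aL,bL])/L\to z|b-a|,\qquad h_T(v[aL,bL])/L\to z_T|b-a|$$
in measure. Applying this on a fine finite grid and using \eqref{coarse}, we see that the maximum of the errors over all $a,b\in[-A,A]$ also tends to $0$ in measure. Hence $\hat\lambda(\mathcal B_{T,L})\to0$ whenever $2A|z-z_T|<\eps/2$.

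The upper limit in $L$ is therefore at most $R$ times the Thurston measure of the set of $\lambda$ with $\ell(\lambda)\leq R$ and $|z-z_T|\geq\eps/4A$. This tends to $0$ because $z_T\to z$ for every $\lambda$.
\end{proof}

Next we describe a configuration of geodesics which, after applying a suitable mapping class, forces laminations to follow a curve. Let $\tilde\gamma_0$ be the axis of $w_0=w_{\gamma_0}$, let $\nu$ be a generic lamination, and let $\alpha$ be a simple curve. A \emph{ladder} is a sequence $(l_j)_{j\in\mathbb Z}$ of leaves of the lift of $\nu$, crossing $\tilde\gamma_0$ in this order, such that:
\begin{itemize}
\item for some $n_0\geq1$ we have $l_{j+n_0}=w_0l_j$ for all $j$;
\item the arc of $\tilde\gamma_0$ between $l_j$ and $l_{j+1}$ has positive transverse measure.
\end{itemize}
The ladder has \emph{span} $m$ if for every $j$ some lift of $\alpha$ crosses both $l_{j-1}$ and $l_{j+m+1}$.

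\begin{lemma}\label{ladder}
Let $\nu$ be generic.
\begin{enumerate}[(i)]
\item If $\gamma_0$ is $\alpha$ or a power of $\alpha$, there is a ladder which has span $m$ for every $m$.
\item If $\Sigma$ is closed, then for any $\gamma_0$ and any $\alpha$ there is a ladder of span $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\nu$ fills, $\iota(\gamma_0,\nu)>0$. For (i), take a leaf $l_0$ crossing $\tilde\gamma_0$ and put $l_j=w_0^jl_0$. The geodesic $\tilde\gamma_0$ is a lift of $\alpha$ and crosses all the $l_j$.

For (ii), let $t:\tilde\gamma_0\to\R$ be the signed transverse measure from a base point. It is continuous and monotone, and $t(w_0x)=t(x)+\iota(\gamma_0,\nu)$. For $\tau\in\R$ the fiber $t^{-1}(\tau)$ is a point or an interval. Its ends lie on leaves $l$ and $l'$ which are either equal or two sides of a complementary ideal triangle. In both cases $l$ and $l'$ contain asymptotic rays.

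By minimality, the ray in $l$ crosses lifts of $\alpha$ arbitrarily far out. The angles of these crossings are bounded below by compactness. So some lift of $\alpha$ crosses both $l$ and $l'$. Crossing is an open condition, and hence this lift crosses every leaf that meets $\tilde\gamma_0$ at a point where $t$ is close enough to $\tau$.

By periodicity and the Lebesgue number lemma there is $\tau_0>0$ with the following property: for every interval $W\subset\R$ of length at most $\tau_0$, a single lift of $\alpha$ crosses all the leaves meeting $t^{-1}(W)$. Choose $n_0$ with $4\iota(\gamma_0,\nu)/n_0\leq\tau_0$, and choose, periodically in $j$, a leaf $l_j$ meeting $\tilde\gamma_0$ where $t=j\,\iota(\gamma_0,\nu)/n_0$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{local}
For each ladder there is $\delta_0>0$ with the following property. If the ladder has span $m\geq2$ and $\delta=(m-1)\delta_0$, then $\nu$ has an open neighborhood $V\subset\CC(\Sigma)$ such that, for every admissible $f$ and all $R,\eps>0$, the sets
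$$\Phi_{T,L}=\{\phi\in\MCG\,:\,\tfrac1L\phi^{-1}\sigma\in V,\ \ell(\phi\gamma_0)\leq RL,\ \phi\gamma_0\text{ irregular}\}$$
satisfy $\lim_{T\to\infty}\limsup_{L\to\infty}L^{-d}|\Phi_{T,L}|=0$.
\end{lemma}

\begin{proof}
\emph{Choice of neighborhoods.} The geodesics which separate $l_j$ from $l_{j+1}$, and share no endpoint with either, form an open subset of $\GG$. It has positive $\nu$-measure, since $\nu$ has no atoms and only finitely many leaves share a given endpoint. Choose an open set $Y_j$ with compact closure in this subset and with $\nu(Y_j)>0$. Also choose an open set $X_j\subset\GG$ which contains a lift of $\alpha$, and whose closure is compact and consists of geodesics crossing both $l_{j-1}$ and $l_{j+m+1}$. We make these choices periodically in $j$, and fix $q>0$ with $\nu(Y_j)>q$ for all $j$. Note that $q$ does not depend on $m$.

Every geodesic in $\overline{X_j}$ crosses every geodesic in $\overline{Y_j}$, and the crossing points form a compact set. Hence there is $M$ such that each $\Gamma$-orbit of pairs of geodesics meets $X_j\times Y_j$ at most $M$ times.

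As $\nu$ is minimal and filling, $\iota(\alpha+\nu,\xi)>0$ for all non-zero $\xi\in\ML$. Recall that the measure of an open subset of $\GG$ is lower semicontinuous on $\CC(\Sigma)$, that $\iota$ is continuous, and that $\ML$ is projectively compact. So there are bounded open neighborhoods $U\subset\ML$ of $\alpha$ and $V\subset\CC(\Sigma)$ of $\nu$ such that, for all $\lambda\in U$, $\mu\in V$, $\xi\in\ML$ and all $j$,
\begin{equation}\label{UV}
\lambda(X_j)>\tfrac12,\qquad\mu(Y_j)>q,\qquad c\,\ell(\xi)\leq\iota(\lambda+\mu,\xi)\leq C\,\ell(\xi).
\end{equation}

From now on $L$ is large in terms of all other parameters, including $T$, and $\phi\in\Phi_{T,L}$.

\smallskip
\emph{The geodesics in $\phi X_j$ follow the curve.} By \eqref{UV}, the set $\phi Y_j$ contains at least $qL$ lifts of $\sigma$, and all of them separate $\phi l_j$ from $\phi l_{j+1}$. Thus
$$\dist(\phi l_j,\phi l_{j+1})\geq\delta_0L,$$
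where $\delta_0$ depends only on $q$ and $\sigma$. Let $p_j$ be the point where $\phi l_j$ crosses $\phi\tilde\gamma_0$. By periodicity,
$$\delta_0L\leq\dist(p_j,p_{j+1})\leq\ell(\phi\gamma_0)\leq RL.$$
Since $\phi\gamma_0$ is irregular, there is a segment $I\subset\phi\tilde\gamma_0$ with $|I|\leq(m-1)\delta_0L$ and $\Delta_T(I)>\eps L$. It lies in $[p_j,p_{j+m}]$ for some $j$, which we now fix.

Let $a\in\phi X_j$ and $b\in\phi Y_j$. Consider the quadrilateral with sides on $\phi\tilde\gamma_0$, $\phi l_{j-1}$, $a$ and $\phi l_{j+m+1}$. In $\mathbb H^2$, each side of a quadrilateral, embedded or not, lies within $2$ of the union of the other three. Points between $\phi l_j$ and $\phi l_{j+m}$ are at distance at least $\delta_0L>2$ from both $\phi l_{j-1}$ and $\phi l_{j+m+1}$. This has two consequences:
\begin{itemize}
\item The endpoints of $I$ are within $2$ of those of a segment $I'\subset a$. By \eqref{stable}, $\Delta_T(I')>\eps L/2$.
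\item The point $a\cap b$ is within $2$ of $[p_{j-1},p_{j+m+1}]$.
\end{itemize}
Put $A=(m+2)R+1$. If $v$ is tangent to $a$ at a point within $1/2$ of $a\cap b$, then $v[-AL,AL]$ contains $I'$. So $v$ projects into $\mathcal B_{T,L}$.

\smallskip
\emph{These vectors have large measure.} Let $\lambda\in U$. Consider the triples $(a,b,x)$ with $a\in\phi X_j$, with $b\in\phi Y_j$ a lift of $\sigma$, and with $x\in a$ within $1/2$ of $a\cap b$. For the product of $\phi\lambda$, counting measure and arc length, they have mass at least $qL/2$.

Send each triple to the tangent line of $a$ at $x$, modulo $\Gamma$. This map is locally measure preserving, and it is at most $CM$-to-one. Indeed, boundedly many lifts of $\sigma$ pass within $1/2$ of $x$, and each $\Gamma$-orbit of pairs meets $\phi X_j\times\phi Y_j$ at most $M$ times because $\phi$ normalizes $\Gamma$. Therefore
\begin{equation}\label{mass}
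\hat\lambda'(\mathcal B_{T,L})\geq cL\qquad\text{for all }\lambda'\in\phi U,
\end{equation}
with $c$ independent of $T$, $L$ and $\phi$.

\smallskip
\emph{The sets $\phi U$ have bounded overlap.} For $\lambda\in U$, \eqref{compare} gives
$$\ell(\phi\lambda)\leq C\iota(\sigma,\phi\lambda)=CL\,\iota(\tfrac1L\phi^{-1}\sigma,\lambda)\leq R'L,$$
where $R'$ depends only on $U$ and $V$. If $\lambda'\in\phi U$, then the last part of \eqref{UV} shows that
$$c\,\ell(\phi^{-1}\xi)\leq\iota(\lambda'+\tfrac1L\sigma,\xi)\leq C\,\ell(\phi^{-1}\xi)\qquad\text{for all }\xi\in\ML.$$
The middle term does not involve $\phi$. So if $\lambda'$ also lies in $\psi U$ for some $\psi\in\Phi_{T,L}$, then $\phi^{-1}\psi$ changes the length of every simple curve by a bounded factor. Only finitely many mapping classes do this. Hence no lamination lies in more than $M'$ of the sets $\phi U$, with $M'$ independent of $T$ and $L$.

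\smallskip
Finally, integrate \eqref{mass} over $\phi U$ and sum over $\phi$. By the invariance and homogeneity of the Thurston measure,
\begin{align*}
|\Phi_{T,L}|\cdot\mu_{\Thu}(U)\cdot cL&\leq M'\int_{\{\ell\leq R'L\}}\hat\lambda(\mathcal B_{T,L})\,d\mu_{\Thu}(\lambda)\\
&=M'L^{d+1}\int_{\{\ell\leq R'\}}\hat\lambda(\mathcal B_{T,L})\,d\mu_{\Thu}(\lambda).
\end{align*}
Since $\mu_{\Thu}(U)>0$, Lemma \ref{leaves} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
By Lemma \ref{short}, each curve of type $\gamma_0$ and length at most $RL$ is $\phi\gamma_0$ for some $\phi$ with $\frac1L\phi^{-1}\sigma$ in the compact set $Z=\{\ell\leq CR\}$. For every generic $\nu$, Lemmas \ref{ladder} and \ref{local} give an open set $V_\nu\ni\nu$ and a number $\delta_\nu>0$. In case (i) we choose the span so large that $\delta_\nu$ exceeds the given $\delta$.

The sets $V_\nu$ cover almost all of $Z$. So we can remove finitely many of them from $Z$ and leave a compact set $Z'$ of arbitrarily small Thurston measure. In case (ii), let $\delta$ be the least of the corresponding numbers $\delta_\nu$. The stabilizer of $\sigma$ is finite, so if $\mu_{\Thu}(Z')$ is small enough, Theorem \ref{es} applied to $\sigma$ gives
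$$\limsup_{L\to\infty}L^{-d}\,|\{\phi\in\MCG\,:\,\tfrac1L\phi^{-1}\sigma\in Z'\}|\leq\eta.$$
None of these choices depends on $f$ or $\eps$. A curve which is irregular for $\delta$ is also irregular for each $\delta_\nu\geq\delta$. So the remaining irregular curves are counted by finitely many applications of Lemma \ref{local}, and contribute $0$ to the double limit.
\end{proof}

\section{Counting curves}\label{counting}

To pass from limit measures to counting we need a lower bound on the length, so that no mass escapes to infinity.

\begin{lemma}\label{tocount}
Suppose that $G_T\to\chi$ approximates $P$, that $\|\chi\|\leq C\ell$, and that $\|P(\gamma)\|\geq c\,\ell(\gamma)$ for all $\gamma$ of type $\gamma_0$. Then
$$\lim_{L\to\infty}\frac{|\{\gamma\in\MCG\cdot\gamma_0\,:\,\|P(\gamma)\|\leq L\}|}{L^d}=C_{\gamma_0}\cdot\mu_{\Thu}(\{\|\chi\|\leq1\})\in(0,\infty).$$
\end{lemma}

\begin{proof}
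The measures in Lemma \ref{approx}, and hence their limit, are supported on the closed set $\{(\mu,x):\|x\|\geq c\,\ell(\mu)\}$. The part of this set where $\|x\|\leq1$ is compact, and its relative boundary lies in $\{\|x\|=1\}$. The level set $\{\|\chi\|=1\}$ is null, because $\chi$ and $\mu_{\Thu}$ are homogeneous. This gives the limit and its finiteness. It is positive because $\|\chi\|\leq C\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{countlinear}]
Since $\rho$ is a quasi-isometric embedding,
$$\ell_\rho(\gamma)\geq\lim_{k\to\infty}\tfrac1k\log\|\rho(w_\gamma^k)\|\geq c\,\ell(\gamma).$$
The proof of Theorem \ref{oseledets} shows that the vector $(F_{k,T}-F_{k-1,T})_{1\leq k\leq n}$ approximates $\gamma\mapsto\Lambda(\rho(w_\gamma))$. Now apply Lemma \ref{tocount}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
As $f$ is undistorted, we have $\ell_f(\gamma)\geq\lim_kf(w_\gamma^k)/k\geq c\,\ell(\gamma)$. By Lemma \ref{tocount} it remains to show that $F_T$ approximates $\ell_f$.

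Let $\ell(\gamma)\leq RL$ with $L$ large, and let $w=uw_\gamma u^{-1}$ be a conjugate with $f(w)=\ell_f(\gamma)$. Then $f(w)\leq f(w_\gamma)\leq CL$, and so $|w|\leq CL$. If $t$ is the distance from $o$ to the axis of $w$, then $\sinh(|w|/2)=\cosh(t)\sinh(\ell(\gamma)/2)$. As $\ell(\gamma)$ is bounded below, $t\leq CL$. The element $u$ carries the axis of $w_\gamma$ to that of $w$. After multiplying it on the right by a power of $w_\gamma$ we therefore have $|u|\leq CL$. Hence there is $C_R$ such that, for all $k\geq1$,
\begin{equation}\label{conjugate}
\tfrac1k\big(f(w_\gamma^k)-C_RL\big)\leq\ell_f(\gamma)\leq f(w_\gamma).
\end{equation}

Given $\eps>0$, choose $k\geq C_R/\eps$ and put $\delta=kR$. If $\gamma$ is regular, then \eqref{powers} holds for both exponents $1$ and $k$. Together with \eqref{conjugate} this gives $|\ell_f(\gamma)-F_T(\gamma)|\leq3\eps L+C$. By Proposition \ref{regular}(i), $F_T$ approximates $\ell_f$.
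\end{proof}

\begin{remark}\label{ambient}
Suppose that $f=|\cdot|_S$ comes from a group $G$ in which any two conjugate elements $w,w'$ are conjugate by an element of length at most $C(|w|_S+|w'|_S)$. Mapping class groups have this property \cite{Tao}. Then \eqref{conjugate} and the lower bound by $c\,\ell(\gamma)$ hold for the least word length in the $G$-conjugacy class of $w_\gamma$. So Theorem \ref{count} holds for this length too, with the same limit.
\end{remark}

\section{Curves that are not simple}\label{nonsimple}

One implication in Theorem \ref{sharp} is contained in Theorem \ref{count}. For the other, fix a primitive non-simple curve $\gamma_1$. We will shorten the curves of type $\gamma_1^k$ whose lengths lie in a sparse sequence of ranges. The following lemma ensures that much longer curves gain almost nothing from these shortcuts.

\begin{lemma}\label{cross}
For every $\varrho>0$ there is $M$ with the following property. Let $\gamma'$ be a primitive non-simple curve, and let $J$ be a segment of a geodesic $a$ with $|J|\geq M\ell(\gamma')$. If both endpoints of $J$ are within $\varrho$ of one lift $a'$ of $\gamma'$, then $J$ is crossed transversally by a $\Gamma$-translate of $a$.
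\end{lemma}

\begin{proof}
Two distinct lifts of $\gamma'$ stay within $3\varrho$ of each other for length at most $M_0\ell(\gamma')$, where $M_0$ depends only on $\varrho$. To see this, let $w$ and $w'$ translate along the two lifts by $\ell(\gamma')$, in the same direction. As long as the lifts stay close, the elements $w^{-i}w'^{\,i}$ move a fixed point by a bounded amount. If there were too many of them, two would coincide, and the axes would be equal.

Let $J'$ be the projection of $J$ to $a'$. Since $\gamma'$ is not simple, there is $u\in\Gamma$ such that $ua'$ crosses $a'$ at a point $x$. Multiplying $u$ on both sides by elements of the stabilizer of $a'$, we can arrange that $x$ and $u^{-1}x$ lie within $\ell(\gamma')$ of the midpoint of $J'$. If $M$ is large, then $J'$ crosses $uJ'$, the endpoints of $J'$ are farther than $3\varrho$ from $ua'$, and those of $uJ'$ are farther than $3\varrho$ from $a'$.

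Now slide the endpoints of $J'$ to those of $J$, and move $uJ'$ accordingly. The two segments stay within $\varrho$ of $a'$ and $ua'$ respectively. So no endpoint of one ever meets the other, and $J$ crosses $uJ$.
\end{proof}

Fix $\beta>0$ so large that $\sum_{w\neq1}e^{-\beta|w|}\leq1/4$.

\begin{lemma}\label{shortcuts}
For every $\theta\in(0,1)$ there are $k\geq1$, $c_0>0$ and a length function $f$, with $\theta|w|\leq f(w)\leq|w|$ and $\sum_{w\neq1}e^{-\beta f(w)}\leq1$, such that the number $N(L)$ of curves $\gamma$ of type $\gamma_1^k$ with $\ell_f(\gamma)\leq L$ satisfies
$$\liminf_{L\to\infty}\frac{N(L)}{L^d}\leq c_0,\qquad\limsup_{L\to\infty}\frac{N(L)}{L^d}\geq\theta^{-d}c_0.$$
\end{lemma}

\begin{proof}
The integer $k$ will be chosen below, in terms of $\theta$ only. By Theorem \ref{es}, the number of curves of type $\gamma_1^k$ and hyperbolic length at most $L$ is asymptotic to $c_0L^d$ for some $c_0>0$.

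Take a sequence $(L_i)$ with $\theta L_{i+1}>L_i$ and $L_{i+1}/L_i\to\infty$. Call $s\in\Gamma$ a \emph{shortcut of level $i$} if its axis passes within $D$ of $o$ and it represents a curve of type $\gamma_1^k$ with length in $[\theta L_i,L_i]$. Give each shortcut $s$ the cost $\theta|s|$, and every other element $s\neq1$ the cost $|s|$. Let $f(w)$ be the least total cost of a factorization of $w$. This is a length function with $\theta|w|\leq f(w)\leq|w|$.

There are $O(L_i^{d+1})$ shortcuts of level $i$, each of cost at least $\theta^2L_i$. If the $L_i$ are large enough, then $\sum_{s\neq1}e^{-\beta\operatorname{cost}(s)}\leq1/2$. Summing over factorizations gives $\sum_{w\neq1}e^{-\beta f(w)}\leq1$.

Every curve of type $\gamma_1^k$ with $\ell(\gamma)\leq L_i$ has $\ell_f(\gamma)\leq\theta L_i+2D$. This proves the bound on the upper limit.

For the lower limit, put $L=\theta^2L_{i+1}/2$, and let $\gamma$ be of type $\gamma_1^k$ with $\ell_f(\gamma)\leq L$. Then $\gamma$ is represented by a product $w=s_1\cdots s_t$ of total cost at most $L$, and every shortcut in it has level at most $i$. Project the points $o,s_1o,s_1s_2o,\dots,wo$ to the axis $a$ of $w$. The intervals $J_1,\dots,J_t$ between consecutive projections cover the circle $a/\langle w\rangle$, and $|J_j|\leq|s_j|$. Those with $|J_j|\leq\operatorname{cost}(s_j)$ have total length at most $L$.

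Suppose that $|J_j|>\operatorname{cost}(s_j)$. Then $s_j$ is a shortcut, representing the $k$-th power of a curve $\gamma'$ of type $\gamma_1$, and
$$\theta k\,\ell(\gamma')\leq|J_j|\leq L_i+2D.$$
The geodesic from $s_1\cdots s_{j-1}o$ to $s_1\cdots s_jo$ lies within $D$ of a lift of $\gamma'$. Once its projection $J_j$ has length at least $1$, it also passes within a universal distance of both ends of $J_j$. So if $k$ is large in terms of $\theta$, Lemma \ref{cross} shows that $J_j$ contains a point where $a$ crosses one of its translates.

The number of such points on $a/\langle w\rangle$ is bounded in terms of $\gamma_1$ and $k$. Hence these exceptional intervals cover a set of length at most $CL_i$. We conclude that $\ell(\gamma)\leq L+CL_i=(1+o(1))L$, which proves the bound on the lower limit.
\end{proof}

To turn these length functions into word lengths we use the following embedding theorem.

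\begin{thm}[Olshanskii \cite{Ols}; see also {\cite[Theorem 1.1]{OO}}]\label{ols}
Let $H$ be a group with an integer valued length function $\|\cdot\|$ which vanishes only at the identity and whose balls grow at most exponentially. Then $H$ embeds in a group $G$ with a finite generating set $S$ so that, for some $B\geq1$, we have $B^{-1}\|h\|\leq|h|_S\leq B\|h\|$ for all $h\in H$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{sharp}]
For $j\geq2$ let $k_j$, $c_j$ and $f_j$ be given by Lemma \ref{shortcuts} with $\theta=1/j$. On the direct sum $H$ of copies $\Gamma_j$ of $\Gamma$ define
$$\|h\|=\sum_{j\,:\,h_j\neq1}\big(\lceil f_j(h_j)\rceil+j\big).$$
This is a length function, and $\sum_he^{-\beta\|h\|}\leq\prod_j(1+e^{-\beta j})<\infty$. So its balls grow at most exponentially. Let $G$, $S$ and $B$ be as in Theorem \ref{ols}, and fix $j>B^2$. On $\Gamma_j$ we have
$$B^{-1}f_j\leq|\cdot|_S\leq Bf_j+B(j+1),$$
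and so $\Gamma_j$ is undistorted in $G$. For this embedding of $\Gamma$ and for $k=k_j$, the ratio in Theorem \ref{sharp} has lower limit at most $B^dc_j$ and upper limit at least $(j/B)^dc_j$. Hence it does not converge.
\end{proof}

\end{document}
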